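\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\W}{\mathcal W}
\newcommand{\Sw}{\mathcal S}
\newcommand{\vac}{\mathbf 1}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Formal inverse Hamiltonian reduction]{Formal inverse Hamiltonian reduction for quasi-lisse vertex algebras and affine $\W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every simple quasi-lisse vertex operator algebra $V$ of CFT type embeds densely into the completed tensor product of the Weyl vertex algebra on $\dim X_V$ generators and a simple $C_2$-cofinite vertex algebra $K$. The effective central charges satisfy $\gamma(V)=\dim X_V+\gamma(K)$. The same method gives a completed inverse quantum Hamiltonian reduction for every simple Lie algebra, every level and every pair of comparable nilpotent orbits. We determine when it descends to simple quotients, and show that it takes irreducible modules to irreducible modules.
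\end{abstract}
\maketitle

\section{Introduction}

In \cite{AK}, the simple Bershadsky--Polyakov algebra $\W_k(sl_3,f_\theta)$ is studied through its realizations inside the Weyl vertex algebra for $k=-5/3$, and inside the half-lattice vertex algebra $\Pi(0)$ for $k=-9/4$. Zhu's algebra restricts the possible modules, and the realizations produce them. Such realizations are now expected to exist in great generality.

\begin{itemize}
\item \emph{Inverse quantum Hamiltonian reduction} should embed $\W^k(\g,f)$ into the tensor product of $\W^k(\g,f')$ and free fields whenever $f\in\overline{G\cdot f'}$. This is known for $sl_2$ \cite{Se,Ad}, for $sl_3$ \cite{AKR,ACG}, for hook-type orbits \cite{Fe}, and in some further families and cases of small rank. D.~Butson and S.~Nair treat type $A$ at generic level \cite{BN}. The associated functors are studied in \cite{FFR}, and reduction by stages for suitable pairs $(f,f')$ in \cite{GJ}.

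\item C.~Beem, C.~Meneghelli and L.~Rastelli \cite{BMR} proposed that the quasi-lisse vertex algebras \cite{ArK} of four-dimensional superconformal theories have \emph{generalized free field realizations}. There should be one free field for each dimension of the associated variety $X_V$, and one residual $C_2$-cofinite factor. Localization of vertex algebras defined by Hamiltonian reduction is developed in \cite{AKM,AFM,ADS}.

\item \emph{Anomaly matching} predicts that the effective central charge of $V$ exceeds that of the residual factor by exactly $\dim X_V$; see \cite{DPK,BR,RR}.
\end{itemize}

The constructions just mentioned start from a presentation of the algebra, by operator products, screening operators or a BRST complex. We start instead from a point of $X_V$, complete the algebra there, and use a new grading to extract an ordinary vertex algebra from the completion. No presentation is required.

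For a graded vertex algebra $U=\bigoplus_d U_d$, all $n$-th products extend to $\widehat U=\prod_dU_d$. A \textbf{formal realization} of $V$ in $U$ is a linear map $\Phi:V\to\widehat U$ which preserves the vacuum and all $n$-th products, and has dense image. The \textbf{growth}, or effective central charge, of $U$ is
\[
\gamma(U)=\limsup_{\beta\to0^+}\ \frac{6\beta}{\pi^2}\,\log\sum_d \dim U_d\,e^{-\beta d}.
\]
Let $\Sw_n$ be the Weyl vertex algebra on $2n$ generators of weight $\frac12$. Then $\gamma(\Sw_n)=2n$.

\begin{theorem}\label{main-ql}
Let $V$ be a simple, conical, quasi-lisse vertex algebra, and let $2n=\dim X_V$.
\begin{itemize}
\item[(1)] There is a simple $C_2$-cofinite graded vertex algebra $K$ and an injective formal realization
$V\hookrightarrow(\Sw_n\otimes K)^{\wedge}$.
\item[(2)] For this $K$ we have $\gamma(V)=\dim X_V+\gamma(K)$.
\end{itemize}
\end{theorem}

In particular $\dim X_V\le\gamma(V)$, and $V$ is $C_2$-cofinite if $\gamma(V)<2$.

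For affine $\W$-algebras the construction works at every nilpotent point, and the residual factor can be identified. Let $S_f=f+\g^e$ be the Slodowy slice. A nilpotent orbit meets $S_f$ precisely when its closure contains $f$.

\begin{theorem}\label{main-W}
Let $\g$ be a simple Lie algebra, $k\in\C$, and $f\in\g$ nilpotent. Let $x\in S_f$ be nilpotent, and put $2d=\dim G\cdot x-\dim G\cdot f$.
\begin{itemize}
\item[(1)] There is an injective formal realization
\[
\W^k(\g,f)\hookrightarrow\big(\Sw_d\otimes\W^k(\g,x)\big)^{\wedge}.
\]
\item[(2)] It descends to an embedding $\W_k(\g,f)\hookrightarrow(\Sw_d\otimes\W_k(\g,x))^\wedge$ if and only if $x\in X_{\W_k(\g,f)}$. In that case $\gamma(\W_k(\g,f))=2d+\gamma(\W_k(\g,x))$.
\end{itemize}
\end{theorem}

An injective formal realization defines a filtration on $V$, by the lowest weight occurring in $\Phi(v)$, whose associated graded algebra is $U$. So $\W^k(\g,f)$ degenerates to $\Sw_d\otimes\W^k(\g,x)$. This is a form of reduction by stages valid for all pairs of orbits. Formal realizations also produce modules.

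\begin{theorem}\label{main-mod}
Let $V$ be a conical vertex operator algebra with a formal realization in $\Sw_n\otimes K$. For every irreducible ordinary $K$-module $N$, the graded dual of $\Sw_n\otimes N$ is an irreducible weak $V$-module. Non-isomorphic $K$-modules give non-isomorphic $V$-modules.
\end{theorem}

These results are weaker than the known explicit realizations in two respects. First, we do not prove that $K$ in Theorem \ref{main-ql} has a conformal vector or non-negative weights. Second, $\Phi(v)$ may be an infinite series. Some weakening is necessary in general type (cf.\ Remark \ref{GK}).

The model for our construction is Weinstein's splitting theorem \cite{We}, in the formal and quantum versions of Kaledin \cite{Ka} and Losev \cite{Lo}. We also use the factorization of fields of weight $\frac12$ due to Goddard and Schwimmer \cite{GS}, and the homotopy of the variational complex \cite{BDK}. The new points are the control of the nilpotent directions of $R_V$, which makes the weight spaces finite-dimensional, and the comparison of growth.

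\subsection*{Setup}
\begin{itemize}
\item Vertex algebras are over $\C$, and are purely even except for the BRST complex in Section \ref{sec-W}. The translation operator is $\partial$.
\item \emph{Graded} means $U=\bigoplus_{d\in\frac1\ell\Z}U_d$ for some $\ell$, with $\vac\in U_0$, $\dim U_d<\infty$, $U_d=0$ for $d\ll0$, and $(U_d)_{(m)}U_{d'}\subset U_{d+d'-m-1}$. \emph{Ordinary} modules are graded in the same way, up to a shift.
\item $V$ is \emph{conical} if it is graded by $\frac12\Z_{\ge0}$, $V_0=\C\vac$, and $V$ is finitely strongly generated. Its grading operator is $H$. For a conical vertex operator algebra we require $H=L_0$.
\item $\W^k(\g,f)$ carries the Dynkin grading, and $\W_k(\g,f)$ is its quotient by the maximal proper graded ideal.
\end{itemize}

\section{Preliminaries}

This section collects elementary facts on gradings, the Li filtration, free fields and growth.

\subsection{Graded modules}

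\begin{lemma}\label{grsimple}
Let $M$ be a graded module over a graded associative algebra. If $M$ has a lowest degree and no non-zero proper graded submodule, then $M$ is irreducible.
\end{lemma}
\begin{proof}
Let $v\ne0$. Some homogeneous operator sends the top component of $v$ to a non-zero vector of lowest degree. This operator kills the other components of $v$.
\end{proof}

In particular, the quotient of a graded vertex algebra by a maximal proper graded ideal is simple.

\subsection{Associated varieties}

Let $F^qV$ be the span of the vectors
\begin{equation}\label{mono}
a^1_{(-m_1-1)}\cdots a^r_{(-m_r-1)}\vac,\qquad m_i\ge0,
\end{equation}
with $a^i\in V$ and $\sum m_i\ge q$. Then $R_V=V/F^1V$ is Zhu's Poisson algebra, and $\gr_FV$ is a commutative differential algebra generated by $R_V$ \cite{Li}. The variety $X_V$ is the reduced spectrum of $R_V$. One calls $V$ \textbf{quasi-lisse} if $X_V$ has finitely many symplectic leaves. In that case $X_V$ is smooth and symplectic on a dense open subset. Derivations preserve nilradicals in characteristic zero, so the nilradical of $R_V$ is a Poisson ideal.

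\begin{lemma}\label{weights}
Let $S$ be a $\Q$-graded commutative differential algebra, with $\partial$ of weight $1$. Let $v_1,\dots,v_s$ be homogeneous elements, each of which has positive weight or satisfies $v_i^t=0$. For $0<\varepsilon<1$ there are $\delta,C>0$ such that every non-zero product of $r$ factors $\partial^jv_i$, with $q$ derivatives in total, has weight at least
\[
(1-\varepsilon)q+\delta r-C .
\]
The constants depend only on $\varepsilon$, $t$ and the list of weights.
\end{lemma}
\begin{proof}
If $v^t=0$, repeated differentiation gives $(\partial v)^{2t-1}=0$. Fix $J\ge1$. In a non-zero product, the number of factors $\partial^jv_i$ with $v_i^t=0$ and $j<J$ is therefore bounded by a constant $C_J$. There are at most $q/J$ factors with $j\ge J$. Choose $\delta>0$ below all positive weights of the $v_i$, and $\Lambda>0$ such that all their weights are at least $\delta-\Lambda$. The product has weight at least $q+\delta r-\Lambda(C_J+q/J)$. Take $J\ge\Lambda/\varepsilon$.
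\end{proof}

\begin{definition}
A non-zero graded vertex algebra $U$ is \textbf{local} if $\bigcap_qF^qU=0$ and $R_U$ is generated by finitely many homogeneous elements, each of positive weight or nilpotent.
\end{definition}

Conical vertex algebras are local. If $U$ is local, Lemma \ref{weights} shows that $F^qU$ lies in weights at least $(1-\varepsilon)q-C$. Hence non-zero graded quotients of $U$ are local too.

\subsection{The Weyl vertex algebra}

Let $E$ be a finite-dimensional superspace with a non-degenerate, even, skew-supersymmetric form $\pi$. We write $\Sw(E)$ for the vertex superalgebra generated by $E$, placed in weight $\frac12$, with $[a_\lambda b]=\pi(a,b)$. For $E$ even of dimension $2n$ this is $\Sw_n$.

\begin{lemma}[cf.\ \cite{GS}]\label{GSlemma}
Suppose that a graded vertex algebra $U$ contains $E\subset U_{1/2}$ with these brackets. Then $U=\Sw(E)\otimes K$, where $K$ is the commutant of $E$. Every ideal of $U$ has the form $\Sw(E)\otimes I$, with $I$ an ideal of $K$.
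\end{lemma}
\begin{proof}
The modes $a_{(m)}$, with $a\in E$ and $m\ge0$, lower the weight. By the algebraic Stone--von Neumann theorem, $U$ and each of its ideals is the tensor product of the Fock module and the joint kernel of these modes.
\end{proof}

\subsection{Growth}

The upper limit defining $\gamma(\Sw_n)$ is a limit, so
\begin{equation}\label{add}
\gamma(\Sw_n\otimes K)=2n+\gamma(K).
\end{equation}

\begin{lemma}\label{compare}
Let $U,U'$ be graded. If $\dim U_{\le m}\le P(m)\dim U'_{\le\lambda m+C}$ for all $m\ge0$, where $P$ is a polynomial and $\lambda>0$, then $\gamma(U)\le\lambda\gamma(U')$.
\end{lemma}
\begin{proof}
Put $Z_U(\beta)=\sum_d\dim U_d\,e^{-\beta d}$. Let $\lambda'>\lambda$ and $\beta'=\beta/\lambda'$. We have $\dim U'_{\le d}\le e^{\beta'd}Z_{U'}(\beta')$. Summing over $m$ gives $Z_U(\beta)\le \beta^{-O(1)}Z_{U'}(\beta')$ as $\beta\to0$. Thus $\gamma(U)\le\lambda'\gamma(U')$.
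\end{proof}

\section{Completion at a point of the associated variety}

Here we attach a local graded vertex algebra to a suitable point $x\in X_V$. We regard $x$ as a linear functional on $V$ which factors through a character of $R_V$, and put $\m=\ker x$. The image of $\m$ in $R_V$ is denoted by $\bar\m$.

\subsection{The filtration defined by a point}

Let $\mathfrak a\subset\m$ be a subspace which strongly generates $V$ and satisfies $\mathfrak a_{(j)}\mathfrak a\subset\mathfrak a+\C\vac$ for $j\ge0$. One may always take $\mathfrak a=\m$. For $p\in\frac12\Z$, let $G^p=G^pV$ be the span of the vectors (\ref{mono}) with $a^i\in\mathfrak a$ and $\sum(m_i+\frac12)\ge p$. Thus $G^p=V$ for $p\le 0$.

\begin{lemma}\label{filtration}
The filtration $G^p$ does not depend on $\mathfrak a$. It satisfies $G^{1/2}=\m$, $F^qV\subset G^q$, and
\begin{equation}\label{product}
(G^p)_{(m)}G^q\subset G^{p+q-m-1}\qquad(m\in\Z).
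\end{equation}
\end{lemma}

The proof is given in Appendix \ref{appA}. It follows that $\gr_GV$ is a vertex algebra, strongly generated by
\[
N(V)=G^{1/2}/G^1=\bar\m/\bar\m^2 ,
\]
with brackets $[a_\lambda b]=\pi_x(a,b):=x(a_{(0)}b)$. The form $\pi_x$ factors through the cotangent space $T_x^*X_V$.

The algebra $\gr_GV$ is spanned by the ordered monomials (\ref{mono}) in a basis of $N(V)$. We call $V$ \textbf{free at $x$} if these monomials are linearly independent. For a tensor product we may take $\mathfrak a=\m_1\otimes\vac+\vac\otimes\m_2$. So $\gr_G$ commutes with tensor products.

\subsection{Contracting points}

Let $V$ be conical. For $h\in V$, the operator $D=H-h_{(0)}$ kills $\vac$ and satisfies
\begin{equation}\label{D}
D(a_{(m)}b)=(Da)_{(m)}b+a_{(m)}Db-(m+1)a_{(m)}b .
\end{equation}
It preserves every $F^qV$ and induces a derivation of $R_V$. If $x\circ D=0$, it also preserves every $G^p$ and acts on $T_x^*X_V$.

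\begin{definition}
The point $x$ is \textbf{contracting} if, for some $h\in V$, we have $x\circ D=0$ and all eigenvalues of $D$ on the radical of $\pi_x$ in $T_x^*X_V$ are positive rational numbers.
\end{definition}

The radical is stable under $D$, because (\ref{D}) gives
\begin{equation}\label{sp}
\pi_x(Da,b)+\pi_x(a,Db)=\pi_x(a,b).
\end{equation}

\begin{lemma}\label{half}
\begin{itemize}
\item[(1)] If $\pi_x$ is non-degenerate on $T_x^*X_V$, then $x$ is contracting.
\item[(2)] If $x$ is contracting, then $h$ can be chosen so that $D$ also acts as $\frac12$ on the quotient of $T_x^*X_V$ by the radical.
\end{itemize}
\end{lemma}
\begin{proof}
The functional $x\circ H$ is a tangent vector to $X_V$ at $x$. In case (1) it equals $\pi_x(h,\cdot)$ for some $h$, and then $x\circ D=0$.

For (2), equation (\ref{sp}) says that $D-\frac12$ lies in the symplectic Lie algebra of the quotient. For $a,b\in\m$, the operator $(a_{(-1)}b)_{(0)}$ is killed by $x$, and acts on $T_x^*X_V$ by $c\mapsto\pi_x(a,c)b+\pi_x(b,c)a$. These operators vanish on the radical and span the symplectic Lie algebra. So we add to $h$ a suitable sum of vectors $a_{(-1)}b$.
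\end{proof}

\subsection{The graded vertex algebra of a contracting point}

Fix $D$ as in Lemma \ref{half}(2), and a $\Q$-linear map $\rho:\C\to\Q$ with $\rho(1)=1$. Every finite-dimensional space on which $D$ acts becomes $\Q$-graded: the generalized eigenspace for $\lambda$ is placed in weight $\rho(\lambda)$. The map $\rho$ is needed because we have no information about the eigenvalues of $D$ in the nilpotent directions.

\begin{proposition}\label{model}
Let $x$ be a contracting point of a conical vertex algebra $V$. Then $\varprojlim V/G^p=\widehat U$ for a local graded vertex algebra $U$, and the natural map $\Phi:V\to\widehat U$ is a formal realization. Moreover:
\begin{itemize}
\item[(i)] $\prod_d(R_U)_d$ is the completion of $R_V$ at $x$, and $\dim X_U\le\dim T_x^*X_V$;
\item[(ii)] $x$ extends to a point of $X_U$, the subspaces $G^pU$ are graded, $\bigcap_pG^pU=0$, and $\gr_GU=\gr_GV$.
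\end{itemize}
\end{proposition}

\begin{proof}
Let $S^{(p)}$ be the associated graded space of $V/G^p$ for the Li filtration. By (\ref{product}) it is a quotient of the differential algebra $\gr_FV$, generated by $R_V/\bar\m^{2p}$. It is finite-dimensional, since $F^qV\subset G^p$ for $q\ge p$ and each $\gr_F^qV$ is a finitely generated $R_V$-module. By (\ref{D}), $S^{(p)}$ is a weight-graded algebra and $\partial$ has weight $1$.

The completion $\widehat R$ of $R_V$ at $x$ is the product of its weight spaces. Let $\mathfrak n$ be the nilradical of $R_V$. The ideal $\mathfrak n\widehat R$ is closed, nilpotent and $D$-stable, so it contains the homogeneous components of its elements. We can therefore lift a basis of $\bar\m/\bar\m^2$ to homogeneous elements $v_i\in\widehat R$, of which $\dim T_x^*X_V$ have positive weight and the rest are nilpotent.

The $v_i$ generate every $S^{(p)}$ as a differential algebra. By Lemma \ref{weights}, for each $d$ the dimension of $(V/G^p)_{\le d}$ is bounded independently of $p$, and it is zero for $d\ll0$. Put $U_d=\varprojlim(V/G^p)_d$ and $U=\bigoplus U_d$. The weights lie in the subgroup of $\Q$ generated by $1$ and the weights of the $v_i$. We obtain $\varprojlim V/G^p=\prod U_d$ as topological vector spaces, and $\Phi$ has dense image.

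By (\ref{product}) all products extend continuously to $\widehat U$, and by (\ref{D}) they respect the weights. In particular $a_{(m)}b=0$ for $a,b\in U$ and $m\gg0$. The vacuum axioms hold by continuity.

To check the Borcherds identity, let $a,b,c\in U$ be homogeneous. Choose $a'\in V$ with $\Phi(a')=a+(\text{higher weights})$, and similarly $b',c'$. Apply $\Phi$ to the Borcherds identity for $a',b',c'$, and take the component of lowest possible weight. The result is the identity for $a,b,c$. Thus $U$ is a graded vertex algebra.

By density and continuity, $\Phi(F^qV)$ and $F^qU$ have the same closure in $\widehat U$. The same holds for $\Phi(G^pV)$ and $G^pU$. The latter space is graded because $x$ vanishes on $U_d$ for $d\ne0$. This proves (ii), and also $\bigcap F^qU=0$. Finally,
\[
\prod_d(R_U)_d=\varprojlim V/(G^p+F^1V)=\widehat R .
\]
Only finitely many non-zero monomials in the $v_i$ have a given weight, so the $v_i$ generate $R_U$. Hence $U$ is local and (i) holds.
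\end{proof}

\section{Splitting off the Weyl vertex algebra}

We now show that the symplectic leaf through $x$ contributes a tensor factor of $U$. Since $U$ may have non-positive weights, its fields of weight $\frac12$ need not be free, and they have to be corrected first.

\begin{theorem}\label{slice}
Let $x$ be a contracting point of a conical vertex algebra $V$, and let $2n$ be the rank of $\pi_x$. Then the algebra $U$ of Proposition \ref{model} is isomorphic to $\Sw_n\otimes K_x$ for a graded vertex algebra $K_x$.
\end{theorem}

The correction is supplied by the following lemma, which is proved in Appendix \ref{appB}.

\begin{lemma}\label{poincare}
Let $S$ be a graded vertex algebra, and let $y^1,\dots,y^{2n}\in S_{1/2}$ generate a copy of $\Sw_n$. Suppose that $E^{ij}(\lambda)\in S[\lambda]$ satisfy $E^{ij}(\lambda)=-E^{ji}(-\lambda-\partial)$ and
\begin{equation}\label{cocycle}
[y^i{}_\lambda E^{jl}(\mu)]-[y^j{}_\mu E^{il}(\lambda)]=[E^{ij}(\lambda)_{\lambda+\mu}\,y^l].
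\end{equation}
Then $E^{ij}(\lambda)=[y^i{}_\lambda c^j]+[c^i{}_\lambda y^j]$ for some $c^j\in S$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{slice}]
By Lemma \ref{half}(2) there are $y^1,\dots,y^{2n}\in U_{1/2}$ such that the matrix $\pi^{ij}=\pi_x(y^i,y^j)$ is invertible. They lie in $G^{1/2}U$. Extend the filtration $G$ to $U[\lambda]$ by giving $\lambda$ degree $1$. By (\ref{product}), $[G^p{}_\lambda G^q]\subset G^{p+q-1}(U[\lambda])$. The error terms
\[
E^{ij}(\lambda)=[y^i{}_\lambda y^j]-\pi^{ij}
\]
lie in $G^{p}(U[\lambda])$ for $p=\frac12$.

Suppose this holds for some $p\ge\frac12$. By skew-symmetry and the Jacobi identity, the classes of the $E^{ij}$ in degree $p$ satisfy the hypotheses of Lemma \ref{poincare} in $S=\gr_GU$. The algebra $S$ is graded both by $G$-degree and by weight. Taking homogeneous components, we may assume that the $c^j$ have $G$-degree $p+\frac12$ and weight $\frac12$.

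Lift the $c^j$ to $U_{1/2}\cap G^{p+1/2}U$, and replace $y^j$ by $y^j-c^j$. Since $[c^i{}_\lambda c^j]$ has degree at least $2p\ge p+\frac12$, the new error terms lie in $G^{p+1/2}(U[\lambda])$.

The coefficient of $\lambda^m$ in $E^{ij}$ always has weight $-m$. The space $U_{\le0}$ is finite-dimensional and $\bigcap G^pU=0$. So the error terms vanish after finitely many steps, and Lemma \ref{GSlemma} applies.
\end{proof}

\section{Growth of formal realizations}

In this section we show that a formal realization of a simple vertex algebra preserves growth, and deduce Theorem \ref{main-ql}. A formal realization can distort weights by a constant factor. The distortion comes from the modes of small index, and these contribute only a polynomial factor to the dimensions.

\begin{theorem}\label{growth}
Let $\Phi:V\to\widehat U$ be a formal realization, with $V$ conical and $U$ local. Then $\gamma(U)\le\gamma(V)$. If $V$ is simple, then $\gamma(U)=\gamma(V)$.
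\end{theorem}

\begin{proof}
Let $a^1,\dots,a^s$ be homogeneous strong generators of $V$, of weights $\Delta_i\le\Delta$. Let $d_0\le0$ be the lowest weight of $U$. Fix an integer $J\ge1$.

\smallskip
(1) We prove $\gamma(U)\le\gamma(V)$. The $R_V$-module $\gr_F^qV$ is generated by monomials in the $\partial^ja^i$, $j\ge1$, with $q$ derivatives in total. Separate the factors with $j<J$ from those with $j\ge J$. There are at most $(q+1)^{sJ}$ possibilities for the first group. The product of the second group has weight at most $q(1+\Delta/J)$. Hence $\gr_F^qV$ has a generating set of size
\[
s_q\le(q+1)^{sJ}\dim V_{\le q(1+\Delta/J)} .
\]

Let $I\subset R_U$ be the ideal generated by the homogeneous generators in the definition of a local algebra. The space $\gr_F^qU/I\gr_F^qU$ is finite-dimensional, and $R_U$ acts on it by scalars. By density, $\Phi$ induces an $R_V$-linear surjection of $\gr_F^qV$ onto this space. So its dimension is at most $s_q$. The weights of $I^r$ tend to infinity with $r$. It follows that $\gr_F^qU$ is generated over $R_U$ by at most $s_q$ homogeneous elements.

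By Lemma \ref{weights}, only those $q$ with $(1-\varepsilon)q\le m+C$ contribute to $U_{\le m}$. Also $\dim(R_U)_{\le m-d_0}$ is bounded by a polynomial in $m$. Lemma \ref{compare} gives
\[
\gamma(U)\le\frac{1+\Delta/J}{1-\varepsilon}\,\gamma(V).
\]
Let $J\to\infty$ and $\varepsilon\to0$.

\smallskip
(2) Assume that $V$ is simple. Write $a^i_t=a^i_{(t+\Delta_i-1)}$; this operator lowers the weight by $t$. Let $\epsilon:V\to V_0=\C$ be the projection. We claim that the graded dual of $V$ is spanned by the functionals
\begin{equation}\label{dualPBW}
\epsilon\circ w,\qquad w=a^{i_1}_{t_1}\cdots a^{i_r}_{t_r},\qquad t_1\ge\dots\ge t_r>0,
\end{equation}
where modes with equal $t$ are ordered by $i$.

First allow arbitrary words $w$. The joint kernel of the functionals $\epsilon\circ w$ is stable under all modes. It is also stable under $\partial$, because $\epsilon\circ\partial=0$. So it is a proper ideal, hence zero, and these functionals span the graded dual.

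Next use induction on $\sum_j\Delta_{i_j}$. The commutator of modes of $a^i$ and $a^{i'}$ is a sum of modes of vectors of weight less than $\Delta_i+\Delta_{i'}$. On a given weight space it is a finite sum of words with smaller $\sum_j\Delta_{i_j}$. We may thus reorder $w$ freely. A mode with $t\le0$ standing next to $\epsilon$ kills it or multiplies it by a scalar. This proves the claim.

Choose words $w$ as in (\ref{dualPBW}), of degree $|w|=\sum t_j\le m$, such that the $\epsilon\circ w$ form a basis of $(V_{\le m})^*$. Let $\xi$ be a functional on $U_0$ with $\xi(\vac)=1$, extended by zero to $\widehat U$. The functional $\xi\circ\Phi\circ w$ vanishes below weight $|w|$, and agrees with $\epsilon\circ w$ in weight $|w|$. So the functionals $\xi\circ\Phi\circ w$ are linearly independent.

Put $M_d=\{\eta\circ\Phi\mid\eta\in(U_{\le d})^*\}$ and $\kappa=\Delta-d_0$. All components of $\Phi(a^i)$ have weight at least $d_0$, so
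\[
M_d\circ a^i_t\subset M_{d+t+\kappa}.
\]
Write $w=w'w''$, where $w'$ consists of the modes with $t\ge J$. There are at most $m/J$ such modes, and hence $\xi\circ\Phi\circ w'\in M_{m(1+\kappa/J)}$. There are at most $(2m+1)^{sJ}$ possibilities for $w''$. Therefore
\[
\dim V_{\le m}\le(2m+1)^{sJ}\dim U_{\le m(1+\kappa/J)} .
\]
Apply Lemma \ref{compare} and let $J\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-ql}]
Choose a smooth point $x$, on a component of $X_V$ of dimension $2n$, at which $\pi_x$ is non-degenerate. It is contracting by Lemma \ref{half}(1). Theorem \ref{slice} gives a formal realization in the local algebra $U=\Sw_n\otimes K_x$.

We have $R_U=\C[y^1,\dots,y^{2n}]\otimes R_{K_x}$. This algebra is finitely generated, and has Krull dimension at most $2n$ by Proposition \ref{model}(i). So $R_{K_x}$ is finite-dimensional.

Let $K$ be the quotient of $K_x$ by a maximal proper graded ideal. It is $C_2$-cofinite, and simple by Lemma \ref{grsimple}. The induced map $V\to(\Sw_n\otimes K)^\wedge$ is a formal realization. Its kernel is a proper ideal, so it is injective. Assertion (2) follows from Theorem \ref{growth} and (\ref{add}).
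\end{proof}

\section{Inverse reduction for affine $\W$-algebras}\label{sec-W}

In this section we prove Theorem \ref{main-W}. We apply Theorem \ref{slice} to $V^k(\g)$, and show that the BRST differential becomes linear in the completion. We identify $x\in\g$ with the character of $R_{V^k(\g)}$ given by $u\mapsto-(x|u)$.

\subsection{The BRST complex}

Fix an $sl_2$-triple containing $f$, with Dynkin grading $\g=\bigoplus_{j\in\frac12\Z}\g_j$, and a homogeneous basis $u_\alpha$ of $\g_{>0}$. Let $\mathcal F$ be the free field algebra generated by the odd ghosts $\varphi_\alpha,\varphi^\alpha$, of ghost degrees $-1,1$, and the even neutral fields $\psi_\alpha$. Here $\psi_\alpha=0$ unless $u_\alpha\in\g_{1/2}$. We use the following facts \cite{KRW,KW,DK}.

\begin{itemize}
\item[(a)] The algebra $\mathcal C=V^k(\g)\otimes\mathcal F$ contains an odd vector
\[
Q=\sum_\alpha\big(u_\alpha+(f|u_\alpha)+\psi_\alpha\big)\varphi^\alpha+(\text{terms cubic in the ghosts})
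\]
with $Q_{(0)}Q=0$, and $\W^k(\g,f)=H^0(\mathcal C,Q_{(0)})$.
\item[(b)] $\W^k(\g,f)$ is freely generated by the classes of $\dim\g^f$ cocycles $J_i$. Take their images in $R_{\mathcal C}$, set the generators of $\mathcal F$ equal to zero, and restrict to $S_f$. The resulting functions are polynomial coordinates on $S_f$.
\end{itemize}

\subsection{The affine vertex algebra at a nilpotent point}

Let $x\in\g$ be nilpotent, with $sl_2$-triple $(e_x,h_x,x)$. Put $D_1=H-\frac12(h_x)_{(0)}$. Then $x\circ D_1=0$. The radical of $\pi_x$ is $\g^x$, and $D_1$ acts on it with eigenvalues in $1+\frac12\Z_{\ge0}$. So $x$ is contracting.

In Lemma \ref{half}(2) we use a symplectic basis of eigenvectors of $D_1$. The correction added to $\frac12h_x$ then has $D_1$-eigenvalue $1$, so $D$ commutes with $D_1$. Let $U$ and $K_x$ be given by Theorem \ref{slice}.

\begin{lemma}\label{affine}
\begin{itemize}
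\item[(1)] $U$ is conical, $U_{1/2}\cong\g/\g^x$, and $U=\Sw(U_{1/2})\otimes K_x$.
\item[(2)] $K_x$ is free at the origin, and $N(K_x)=\g^x$.
\item[(3)] $D_1$ acts on $K_x$ as its grading operator.
\end{itemize}
\end{lemma}
\begin{proof}
The weights on $N(U)=\g$ are $\frac12$ on $\g/\g^x$, and at least $1$ on $\g^x$. Homogeneous lifts of a basis of $N(U)$ strongly generate $U$. This gives (1).

To compute $G^p$ for $V^k(\g)$, take $\mathfrak a=\{u+(x|u)\vac\mid u\in\g\}$. Reordering a monomial only adds monomials of higher $G$-degree. So $V^k(\g)$ is free at $x$ by the PBW theorem. Since $\gr_GV^k(\g)=\Sw(U_{1/2})\otimes\gr_GK_x$, we get (2).

The operator $D_1$ acts semisimply on each $U_d$. It preserves $U_{1/2}$, and hence $K_x$. Its difference with the grading operator is a semisimple derivation of $K_x$ which vanishes on $N(K_x)=\g^x$. Therefore this difference is zero.
\end{proof}

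\subsection{Linearization of the differential}

Now let $x\in S_f$ be nilpotent. Give all generators of $\mathcal F$ weight $\frac12$. Then
\[
A=U\otimes\mathcal F=\Sw(E)\otimes K_x,\qquad E=A_{1/2},
\]
and $\Phi$ extends to a formal realization $\mathcal C\to\widehat A$.

Since $\g^e\subset\g_{\ge0}$, the functions $u_\alpha+(f|u_\alpha)$ vanish on $S_f$. Hence the weight components of $\Phi(Q)$ are
\[
\Phi(Q)=Q_1+Q_{3/2}+\cdots,\qquad Q_1=\sum_\alpha z_\alpha\varphi^\alpha,\qquad z_\alpha=\bar u_\alpha+\psi_\alpha ,
\]
where $\bar u_\alpha$ is the class of $u_\alpha$ in $\g/\g^x$.

The map $\operatorname{ad}f$ is injective on $\g_{>0}$. Looking at components of lowest degree, we get $\g^x\cap\g_{>0}=0$. So the $z_\alpha$ are linearly independent. They span an isotropic subspace of $E$, because $(Q_1)_{(0)}Q_1=0$.

Choose an isotropic family of even vectors $z^\alpha$ dual to the $z_\alpha$. Let $E''$ be the span of the $z_\alpha,z^\alpha,\varphi_\alpha,\varphi^\alpha$, and let $E'$ be its orthogonal complement in $E$. Then $E'$ is even, and
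\[
\dim E'=\dim G\cdot x+\dim\g_{1/2}-2\dim\g_{>0}=2d .
\]
Thus $A=\Sw(E'')\otimes B$, where $B=\Sw_d\otimes K_x$. Put $d_1=(Q_1)_{(0)}$.

\begin{lemma}\label{linear}
We have $H(\widehat A,d_1)=\widehat B$. There is a continuous automorphism $\sigma$ of $\widehat A$, preserving the ghost degree, such that $\sigma-1$ raises weights and $\sigma\Phi:(\mathcal C,Q_{(0)})\to(\widehat A,d_1)$ is a chain map.
\end{lemma}
\begin{proof}
As a vector space, $\Sw(E'')$ is the polynomial superalgebra on the derivatives of its generators. The operator $d_1$ kills $B$. It acts on this polynomial algebra as the derivation with $\varphi_\alpha\mapsto\pm z_\alpha$ and $z^\alpha\mapsto\pm\varphi^\alpha$. Reversing these arrows gives a derivation $\theta$ of the polynomial algebra which commutes with $\partial$, and $d_1\theta+\theta d_1$ is the polynomial degree. This proves the first assertion. It also shows that $(A/\partial A,d_1)$ has no cohomology in ghost degree $1$.

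We work in the Lie superalgebra $\widehat A/\partial\widehat A$, with bracket $a_{(0)}b$. Suppose that, after applying an automorphism, the class of $\Phi(Q)$ is $Q_1+Q'+(\text{higher weights})$, where $Q'$ has weight $r>1$. The relation $Q_{(0)}Q=0$ gives $d_1Q'=0$. So $Q'=d_1b$ for some $b$ of weight $r$ and ghost degree $0$.

The derivation $b_{(0)}$ raises weights by $r-1$. Hence $\exp b_{(0)}$ is an automorphism of $\widehat A$. It removes the term $Q'$, since $[b,Q_1]=-d_1b$. The product of these automorphisms, for $r=\frac32,2,\dots$, converges to the required $\sigma$.
\end{proof}

Passing to cohomology gives a map $\Psi:\W^k(\g,f)\to\widehat B$ which preserves all products. The component of $\Psi(v)$ in weight zero is $x(v)$.

\begin{lemma}\label{injective}
The map $\Psi$ is an injective formal realization.
\end{lemma}
\begin{proof}
Put $\tilde J_i=J_i-x(J_i)\vac$. We first show that the $\Psi(\tilde J_i)$ form a basis of $N(B)$. Suppose that a linear combination $v$ of the $\tilde J_i$ maps to zero in $N(B)$. The map $\sigma\Phi$ induces an isomorphism of complexes $N(\mathcal C)\cong N(A)$. So the class of $v$ in $N(\mathcal C)$ is a coboundary.

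In ghost degree $0$, the coboundaries in $N(\mathcal C)$ are spanned by the $u_\alpha+(f|u_\alpha)+\psi_\alpha$. These restrict to zero on $S_f$. Thus $v|_{S_f}$ has zero differential at $x$, and $v=0$ by (b). Since $\dim N(B)=2d+\dim\g^x=\dim\g^f$, we have a basis.

By (b), the ordered monomials in the $\tilde J_i$ form a basis of $\W^k(\g,f)$. By Lemma \ref{affine}(2), the leading terms of their images form a basis of $\gr_GB$. Hence $\Psi$ is injective and has dense image.
\end{proof}

\subsection{Proof of Theorem \ref{main-W}}

For (1) it remains to show that $K_x\cong\W^k(\g,x)$. The algebra $K_x$ was defined without reference to $f$. So we may take $f=x$, with the same $sl_2$-triple. Then $d=0$ and $B=K_x$.

The conformal grading of $\W^k(\g,x)$ is induced by the operator $D_1+H_{\mathcal F}$ on $\mathcal C$, where $H_{\mathcal F}$ is the usual conformal grading of $\mathcal F$. This operator acts semisimply on each weight space of $A$, and $Q$ has eigenvalue $1$. In Lemma \ref{linear} we may choose every $b$ of eigenvalue $1$. Then $\sigma$ commutes with the operator. By Lemma \ref{affine}(3), $\Psi$ maps $\W^k(\g,x)_\Delta$ into $(K_x)_\Delta$. By Lemma \ref{injective} it is an isomorphism onto $K_x$. This proves (1).

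Let us prove (2). Put $\bar B=\Sw_d\otimes\W_k(\g,x)$, which is simple by Lemma \ref{GSlemma}. Let $\bar\Psi$ be the induced formal realization of $\W^k(\g,f)$ in $\bar B$, and let $I$ be the maximal proper graded ideal of $\W^k(\g,f)$.

If $\bar\Psi(I)=0$, then $x(I)=0$, which means that $x\in X_{\W_k(\g,f)}$. Conversely, assume $x(I)=0$. By density, the lowest components of the elements of $\bar\Psi(I)$ span an ideal of $\bar B$. This ideal lies in positive weights, so it is zero. Hence $\bar\Psi(I)=0$. The induced map is injective because $\W_k(\g,f)$ is simple. The formula for $\gamma$ follows from Theorem \ref{growth} and (\ref{add}). \qed

\begin{remark}\label{GK}
Suppose that $V^k(\g)$ embeds into the tensor product of the principal $\W$-algebra with Weyl and half-lattice vertex algebras, and that the induced map of associated varieties is birational over $\g/\!/G$. Then $\C(\g)$ is purely transcendental over $\C(\g)^G$. By \cite{CKPR}, this fails unless $\g$ has type $A$, $C$ or $G_2$. So Theorem \ref{main-W}(1) has no birational version in general. Premet \cite{Pr} used the same obstruction to disprove the Gelfand--Kirillov conjecture.
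\end{remark}

\section{Construction of irreducible modules}

The series $\Phi(a)$ do not act on ordinary $U$-modules, but they do act on their graded duals. We use this to prove Theorem \ref{main-mod}, and then return to the examples of \cite{AK}.

\begin{proof}[Proof of Theorem \ref{main-mod}]
Put $U=\Sw_n\otimes K$ and $M=\Sw_n\otimes N$, an irreducible ordinary $U$-module. Let $M^*$ be its graded dual. For $\eta\in M^*$ and $a\in V$ define
\[
\eta\cdot a_{(m)}=\sum_d\eta\circ(\Phi(a)_d)_{(m)} .
\]
The term of weight $d$ lowers the degree of $\eta$ by $d-m-1$. So the sum is finite, and it vanishes for $m\ll0$.

These operators satisfy the Borcherds identity, read from the right. Indeed, after evaluation on a vector of $M$, it becomes a finite sum of Borcherds identities for $U$. Therefore
\[
Y^*(a,z)\eta=\eta\cdot Y\big(e^{zL_1}e^{\pi iL_0}z^{-2L_0}a,\,z^{-1}\big)
\]
makes $M^*$ a weak $V$-module. This is the computation of \cite[Theorem 5.2.1]{FHL}, in the form given in \cite{DLM} for non-integral weights; $L_0$ and $L_1$ act here only on $V$.

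Fix $u\in U$, $m\in\Z$ and finitely many vectors of $M^*$. By density there is $a\in V$ such that $a_{(m)}$ and $u_{(m)}$ agree on these vectors. So $V$-submodules of $M^*$, and $V$-homomorphisms between modules of this kind, are compatible with all modes of $U$.

Under the modes of $U$, the space $M^*$ has no non-zero proper graded submodule. By Lemma \ref{grsimple} it is irreducible. Its subspace of lowest degree is the joint kernel of all degree-lowering words in these modes. An isomorphism $M_1^*\cong M_2^*$ preserves this subspace, so it is homogeneous. Its transpose gives $M_1\cong M_2$, and hence $N_1\cong N_2$.
\end{proof}

\begin{remark}
Let $\g=sl_3$, $f=f_\theta$ and $k=-3+p/q$, with $p,q\ge3$ coprime. The associated variety of the simple Bershadsky--Polyakov algebra is the surface of nilpotent points of $S_f$ \cite{Ar1,Ar2}. Theorem \ref{main-W} gives a completed analogue of the embedding in \cite{AKR}, with a $\W_3$ minimal model as the residual factor. The identity for $\gamma$ reads
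\[
4-\frac{24}{pq}=2+\Big(2-\frac{24}{pq}\Big).
\]
The minimal model is trivial exactly when $\{p,q\}=\{3,4\}$. These are the levels $k=-9/4$ and $k=-5/3$, where the realizations in \cite{AK} involve free fields only.
\end{remark}

\appendix

\section{Proof of Lemma \ref{filtration}}\label{appA}

We first show that $a_{(m)}G^q\subset G^{q-m-1/2}$ for $a\in\mathfrak a$. For $m<0$ this is the definition. For $m\ge0$ we have $a_{(m)}\vac=0$, and we use induction on the length of a monomial $v=b_{(-l-1)}v'$ of degree $q$. Then
\[
a_{(m)}v=b_{(-l-1)}a_{(m)}v'+\sum_{j\ge0}\binom mj(a_{(j)}b)_{(m-l-1-j)}v' .
\]
The first term lies in $G^{q-m-1/2}$ by induction. Write $a_{(j)}b=c+\nu\vac$, with $c\in\mathfrak a$ and $\nu\in\C$. The term containing $c$ lies in $G^{q-m+j}$. The term containing $\nu$ vanishes unless $m=l+j$, and in that case $v'\in G^{q-l-1/2}\subset G^{q-m-1/2}$.

The mode $(a_{(-l-1)}u)_{(m)}$ is a locally finite linear combination of the operators
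\[
a_{(-l-1-j)}u_{(m+j)},\qquad u_{(m-l-1-j)}a_{(j)}\qquad(j\ge0).
\]
So (\ref{product}) follows by induction on the length of a monomial in $G^p$.

Every non-empty monomial is killed by $x$, and $V=\C\vac+G^{1/2}$. Hence $G^{1/2}=\m$. By (\ref{product}), $G^p$ then contains all monomials of degree at least $p$ with letters in $\m$. This proves independence of $\mathfrak a$. Finally, (\ref{product}) with $p=0$ gives $F^qV\subset G^q$. \qed

\section{Proof of Lemma \ref{poincare}}\label{appB}

Let $y_i$ be the basis of the span of the $y^j$ with $[y^j{}_\lambda y_i]=\delta^j_i$. Put $P^j_\mu u=[y^j{}_\mu u]$. Define $\iota_i:S[\lambda]\to S$ by $\iota_i(\lambda^mu)=(\partial^my_i)_{(-1)}u$. For $p(\lambda)\in S[\lambda]$ we have
\begin{equation}\label{rules}
P^j_\mu\,\iota_i\,p=\iota_i\,P^j_\mu\,p+\delta^j_i\,p(\mu),\qquad
\iota_i\big((\lambda+\partial)p\big)=\partial\,\iota_i\,p .
\end{equation}
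By Lemma \ref{GSlemma}, $S=\Sw_n\otimes S'$. The operator
\[
\mathcal N=\sum_i\iota_iP^i_\lambda=\sum_{i}\sum_{m\ge0}(y_i)_{(-m-1)}\,y^i_{(m)}
\]
is the polynomial degree on $\Sw_n$. It commutes with $\partial$, and $P^j_\mu$ lowers it by one.

Put $b^j=\sum_i\iota_iE^{ij}$, and apply $\sum_i\iota_i$ to (\ref{cocycle}). By (\ref{rules}), the left side becomes
\[
\mathcal NE^{jl}(\mu)-[y^j{}_\mu b^l]+E^{jl}(\mu).
\]
By skew-symmetry, the right side of (\ref{cocycle}) is $-P^l_\nu E^{ij}(\lambda)$ evaluated at $\nu=-\lambda-\mu-\partial$. By (\ref{rules}) it becomes
\[
-\big(P^l_\nu b^j-E^{lj}(\nu)\big)\Big|_{\nu=-\mu-\partial}=[b^j{}_\mu y^l]-E^{jl}(\mu).
\]
Therefore
\[
(\mathcal N+2)E^{jl}(\mu)=[y^j{}_\mu b^l]+[b^j{}_\mu y^l],
\]
and the vectors $c^j=(\mathcal N+1)^{-1}b^j$ have the required property. \qed

\end{document}
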